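\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{openproblem}{Open Problem}

\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\IP}{\mathsf{IP}}
\newcommand{\THR}{\mathsf{THR}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\OR}{\mathsf{OR}}

\title{A Switching Lemma for Polytopes\\ and Depth-Three Threshold Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Superpolynomial lower bounds for threshold circuits of depth three are a
long-standing goal of complexity theory. They are known when the bottom layer
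consists of AND gates and the other two consist of majority gates. We treat
circuits with AND and OR gates in the \emph{middle} layer.

We prove that inner product modulo~$2$ requires such circuits of size
$2^{n^{\Omega(1)}}$. The output gate may have arbitrary real weights and all
fan-ins are unbounded. The bottom gates are majorities or, more generally,
threshold gates with integer weights up to $n^{1/4-\varepsilon}$. We also show
that inner product has exponentially small correlation with every intersection
of $2^{n^{\Omega(1)}}$ such halfspaces.

Both results come from a switching lemma with exponentially small failure
probability: after a random restriction, membership in a polytope is decided by
the values of a few linear forms and a few variables.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{threshold gate} is a Boolean function given by a linear inequality
$$
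a_1x_1+\ldots+a_nx_n\le b .
$$
It has \emph{weight} $w$ if all $a_j$ are integers with $|a_j|\le w$. For
example, the majority of any set of literals has weight~$1$. We write $\THR$ for
arbitrary threshold gates, $\THR_w$ for gates of weight~$w$, and $\MAJ$ for gates
whose weight is polynomial in the size of the circuit. Layers of a circuit are
listed from the output to the inputs. Thus an $\AND\circ\THR$ circuit accepts the
Boolean points of a convex polytope.

Much is known about depth two. Hajnal et al.~\cite{HMPST} showed that inner
product modulo~$2$ requires $\MAJ\circ\MAJ$ circuits of exponential size.
Forster's bound on sign-rank extends this to
$\THR\circ\MAJ$~\cite{Forster,FKLMSS}. Recent bounds for other output gates can be
found in~\cite{Tomar}.

For depth three the picture is far less complete. For majority circuits
computing functions in $\mathsf{P}$ the known bounds are polynomial~\cite{KW}.
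Stronger bounds hold when the bottom layer is Boolean. H\aa stad and
Goldmann~\cite{HG} proved an exponential bound for $\MAJ\circ\MAJ\circ\AND$
circuits with small bottom fan-in. Razborov and Wigderson~\cite{RW} proved the
bound $n^{\Omega(\log n)}$ for arbitrary bottom fan-in.

Circuits with a Boolean middle layer take a weighted vote of polytopes. They
arise from systems of min-plus inequalities~\cite{HP} and from nearest neighbor
representations~\cite{DPR}. The algorithmic method gives lower bounds against
them for languages in $\mathsf{NEXP}$ and $\mathsf{NQP}$, provided the output
gate has small weights~\cite{Williams,CR}. We know of no superpolynomial bound in
the literature for $\THR\circ\AND\circ\THR_1$, or even for
$\MAJ\circ\AND\circ\THR_1$, for a function in $\mathsf{P}$.

The two standard methods both fail on this class. It contains the
$\mathsf{AC}^0$ circuits of depth three, so it contains functions of exponential
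sign-rank~\cite{RS}. And a random restriction fails to trivialize a majority gate
with inverse polynomial probability, which is too large for a union bound over
the gates.

\paragraph{Our results.}
We show that every $\THR\circ\{\AND,\OR\}\circ\THR_w$ circuit for inner product
on $n$ variables has size $2^{\Omega(\kappa)}$, where
$$
\kappa=\left(\frac{n}{(w\log n)^4}\right)^{1/15}.
$$
This is exponential for unweighted majority gates at the bottom, and for all
$w\le n^{1/4-\varepsilon}$. We also show that the correlation of inner product
with an intersection of $2^{c\kappa}$ halfspaces of weight $w$ is at most
$2^{-c\kappa}$, for a constant $c>0$.

The main tool is a switching lemma. Consider a polytope given by $2^r$
inequalities of small weight. With probability $1-2^{-\Omega(r)}$, a suitable
random restriction turns it into a function determined by $O(r)$ of its linear
forms and $O(r\log n)$ adaptively chosen variables.

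The bound on the bottom weights is a real limitation of our proof, which does
not reach all polynomial weights. Dropping it altogether would give lower bounds
for $\THR\circ\THR$, a well-known open problem (see~\cite{CM}).

\paragraph{Our techniques.}
The core of the paper is a geometric statement. At all but an exponentially
small fraction of Boolean points near a polytope, the normals of the nearly tight
inequalities are $\ell_1$-close to a space of small dimension. To prove it we
assign pairwise disjoint regions of $[-1,1]^n$ to Boolean points and show that an
exceptional point receives exponentially more than its share of the volume. The
regions come from the supporting hyperplanes of a single convex function, which
is a maximum over all independent tuples of inequalities.

Once the few spanning forms are fixed, integrality makes each inequality depend
on few free variables. Then H\aa stad's lemma applies.

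\paragraph{Other works on intersections of halfspaces.}
Nazarov's bound on the Gaussian surface area of a polytope (see~\cite{KOS})
charges the facets to disjoint outer regions. Kane~\cite{Kane} proved a Boolean
counterpart, the bound $O(\sqrt{n\log S})$ on the average sensitivity of an
intersection of $S$ halfspaces. Anticoncentration bounds for polytopes appear
in~\cite{HKM,OST}. These results bound the probability of being near the
boundary, which can be inverse polynomial. Our geometric statement is a
higher-order version in which the bound becomes exponential. Its proof borrows
the idea of disjoint regions. It is also similar in spirit to the satisfiability
coding lemma~\cite{PPZ}.

Servedio and Tan~\cite{ST} constructed pseudorandom generators for intersections
of low-weight halfspaces. They treat sparse inequalities as a CNF, as we do at
one step. Random restrictions of single threshold gates were studied
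in~\cite{CSS,KW}. The plan of first restricting a circuit and then applying a
communication bound goes back to~\cite{RW}.

Section~\ref{sec:prelim} fixes notation and lists the known facts we use.
Section~\ref{sec:results} gives the precise statements.
Section~\ref{sec:degenerate} proves the geometric statement,
Section~\ref{sec:switching} the switching lemma, and Section~\ref{sec:lower} the
lower bounds.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary unless written $\ln$, and $t_+=\max(t,0)$. Inputs range
over $\cube$. Passing between this encoding and $\{0,1\}^n$ does not change the
weight of a gate.

\paragraph{Polytopes and circuits.}
An \emph{$(S,w)$-polytope} $K$ is a system of at most $S$ inequalities
$$
\ip{a_s}{x}\le b_s,\qquad a_s\in\mathbb{Z}^n,\quad \|a_s\|_\infty\le w,\quad
b_s\in\mathbb{Z}.
$$
Integrality of $b_s$ loses no generality. We identify $K$ with the function
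$\cube\to\{0,1\}$ equal to $1$ on the solutions, and we put
$$
u_s(x)=\ip{a_s}{x}-b_s\in\mathbb{Z}.
$$

A $\THR\circ\{\AND,\OR\}\circ\THR_w$ circuit has a bottom layer of threshold
gates of weight $w$, a middle layer of AND and OR gates, and an output threshold
gate with real weights. Its \emph{size} is the number of gates. The negation of a
gate of weight $w$ again has weight $w$. Hence in a circuit of size $S$ each
middle gate computes $K$ or $1-K$ for some $(S,w)$-polytope $K$.

\paragraph{Restrictions.}
For $x\in\cube$ and $I\subseteq\{1,\ldots,n\}$, let $Q(x,I)$ be the subcube of
points that agree with $x$ outside $I$. A \emph{$q$-random restriction} passes to
$Q(x,I)$, where $x$ is uniform and each coordinate lies in $I$ independently with
probability~$q$.

\begin{fact}[H\aa stad~\cite{Hastad}; see {\cite[Section 4.4]{ODonnell}}]
\label{fact:hastad}
Let $f$ be a CNF of width at most $k$. After a $q$-random restriction, the
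decision tree depth of $f$ is at least $d$ with probability at most $(5qk)^d$.
\end{fact}

For inner product we need variables to survive in pairs, so we use a slightly
more general distribution.

\begin{definition}
Fix a partition of $\{1,\ldots,n\}$ into \emph{blocks} of size $1$ or $2$. A
\emph{$(p,q)$-random subcube} is $Q(x,I')$, obtained as follows. The point $x$ is
uniform. Each block is included in a set $I$ with probability $p$. Each
coordinate of $I$ is included in $I'$ with probability $q$. All these choices are
independent.
\end{definition}

If all blocks have size $1$, this is the usual $pq$-random restriction.

\paragraph{Inner product.}
For even $n$ let $\IP_n(x)=(-1)^k$, where $k$ is the number of indices $i$ with
$x_{2i-1}=x_{2i}=-1$. We view a function of $2t$ variables as a $2^t\times2^t$
matrix, with rows indexed by the odd variables and columns by the even ones. A
\emph{rectangle} is the product of a set of rows and a set of columns.

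\begin{fact}[Lindsey's lemma; see~\cite{HMPST}]\label{fact:lindsey}
For every rectangle $R$ and uniform $x$ we have
$|\E[\mathbf{1}_R(x)\,\IP_{2t}(x)]|\le2^{-t/2}$.
\end{fact}

\begin{fact}[Forster~\cite{Forster}]\label{fact:forster}
A real matrix with nonzero entries whose sign pattern is $\IP_{2t}$ has rank at
least $2^{t/2}$.
\end{fact}

\section{Statements of the Results}\label{sec:results}

\subsection{Lower bounds}

Recall that $\kappa=(n/(w\log n)^4)^{1/15}$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,\kappa_0>0$ such that the following holds for all
even $n$ and all integers $w\ge1$ with $\kappa\ge\kappa_0$.
\begin{enumerate}
\item[(i)] Every $\THR\circ\{\AND,\OR\}\circ\THR_w$ circuit computing $\IP_n$ has
size greater than $2^{c\kappa}$.
\item[(ii)] For every $(2^{c\kappa},w)$-polytope $K$ and uniform $x$,
$$
|\E[K(x)\,\IP_n(x)]|\le2^{-c\kappa}.
$$
\end{enumerate}
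\end{theorem}

Parity has $\THR_1\circ\THR_1$ circuits of linear size, so $\IP_n$ has
$\THR_1\circ\THR_1\circ\AND$ circuits of linear size. By part~(i), exchanging the
two lower layers can increase the size exponentially.

\begin{openproblem}
Does Theorem~\ref{thm:main}(i) hold, with a bound $2^{n^{\Omega(1)}}$, for bottom
gates of weight $n^C$ for every constant $C$?
\end{openproblem}

\subsection{The switching lemma}

\begin{definition}
A polytope $K$ is \emph{$(k,d)$-simple} on a subcube $Q$ if there is a set $J$ of
at most $k$ of its inequalities with the following property. For every choice of
integers $(c_s)_{s\in J}$, some decision tree of depth at most $d$ agrees with
$K$ on the \emph{slice}
$$
\{z\in Q \mid \ip{a_s}{z}=c_s\text{ for all }s\in J\}.
$$
\end{definition}

\begin{theorem}[Switching Lemma for Polytopes]\label{thm:switching}
Let $r\le m$, $w$ and $n$ be positive integers with
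\begin{equation}\label{eq:condition}
2000\,r^{3/2}m^2w^2\le\sqrt n .
\end{equation}
Put $p=m/(12n)$ and $q=1/(80r)$. For any partition into blocks, a
$(2^r,w)$-polytope is $(4r,\,3r\log n)$-simple on a $(p,q)$-random subcube with
probability at least $1-7\cdot2^{-r/2}$.
\end{theorem}

For $w=1$ and $r=n^{o(1)}$ this allows $n^{1/4-o(1)}$ variables to remain free.

\subsection{Nearly tight inequalities}

\begin{definition}
A sequence of vectors is \emph{$\eta$-independent} if each of them has
$\ell_1$-distance greater than $\eta$ from the real span of the preceding ones.
A point $x\in\cube$ is \emph{$(k,D,\eta)$-degenerate} for a polytope if
\begin{enumerate}
\item $u_s(x)\le D$ for all $s$, and
\item there is an $\eta$-independent sequence $a_{s_1},\ldots,a_{s_k}$ with
$u_{s_i}(x)\ge-D$ for all $i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:degenerate}
Let $r,D,w$ be positive integers and let $\eta=720\,r^{3/2}Dw\sqrt n$. For every
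$(2^r,w)$-polytope, the fraction of $(4r,D,\eta)$-degenerate points in $\cube$ is
at most $4\cdot2^{-r/2}$.
\end{theorem}

This does not follow from a union bound. There may be about $2^{4r^2}$ sequences
of inequalities, and a single one can be tight with probability $n^{-O(r)}$.

\section{Degenerate Points Are Rare}\label{sec:degenerate}

Throughout this section the polytope and the parameters are as in
Theorem~\ref{thm:degenerate}, and ``degenerate'' means $(4r,D,\eta)$-degenerate.

We begin with the idea. For a function $\Phi$ on the cube and a vector
$c\in[-1,1]^n$, look at the Boolean point that maximizes $\ip{c}{z}-\Phi(z)$. If
$\Phi=0$, each point $x$ wins on one orthant. If $\Phi$ has a supporting
hyperplane of slope $v$ at $x$, then $x$ wins on that orthant shifted by $v$. We
construct one function $\Phi$ that has $2^r$ short, well separated slopes at
almost every degenerate point. The shifted orthants are then almost disjoint, so
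each such point wins too often for there to be many of them.

\subsection{The potential}

Let $\mathcal T$ be the set of sequences $J=(s_1,\ldots,s_{4r})$ for which
$a_{s_1},\ldots,a_{s_{4r}}$ is $\eta$-independent. If $\mathcal T$ is empty there
are no degenerate points. So we assume it is nonempty, and in particular
$4r\le n$. Put
$$
t_s(z)=u_s(z)+3D,\qquad \theta=\frac r\eta=\frac1{720\,Dw\sqrt{rn}},
$$
and define
$$
\Phi(z)=\theta\max_{J\in\mathcal T}\ \sum_{s\in J}\big(t_s(z)_+\big)^2 .
$$

We need the following property of squares of integers.

\begin{lemma}\label{lem:square}
Let $t$ and $t'$ be integers. The inequality
$$
(t'_+)^2\ge(t_+)^2+\lambda(t'-t)
$$
holds for $\lambda=2t_+$. If $t\ge1$, it also holds for $\lambda=2t\pm1$.
\end{lemma}

\begin{proof}
The first statement is convexity. Let $t\ge1$ and $\lambda=2t\pm1$. For $t'\ge0$
the difference of the two sides is $(t'-t)(t'-t\mp1)$. This is a product of two
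consecutive integers, hence nonnegative. For $t'<0$ the left side is the same as
at $t'=0$, and the right side is smaller because $\lambda>0$.
\end{proof}

Call $x\in\cube$ \emph{balanced} if $|\ip{a_s}{x}|\le2w\sqrt{rn}$ for all $s$. By
Hoeffding's inequality, the fraction of unbalanced points is at most
\begin{equation}\label{eq:unbalanced}
2^r\cdot2e^{-2r}\le2\cdot2^{-r}.
\end{equation}

\begin{lemma}\label{lem:slopes}
For every balanced degenerate point $x$ there is a set $V(x)$ of $2^r$ vectors in
$\mathbb{R}^n$ such that, for all $v\in V(x)$,
\begin{enumerate}
\item[(a)] $\Phi(z)\ge\Phi(x)+\ip{v}{z-x}$ for all $z\in\cube$;
\item[(b)] $\|v\|_\infty\le\frac1{20}\sqrt{r/n}$ and $|\ip{v}{x}|\le r/10$;
\item[(c)] $\|v-v'\|_1\ge2r$ for every other $v'\in V(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x$ is degenerate, $t_s(x)\le4D$ for all $s$, and some sequence in
$\mathcal T$ has $t_s(x)\ge2D$ for all its members. Let $J\in\mathcal T$ attain
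the maximum in the definition of $\Phi(x)$. Then
$$
\sum_{s\in J}\big(t_s(x)_+\big)^2\ge4r\cdot4D^2=16rD^2 ,
$$
while each term is at most $16D^2$. So we can choose a set $J'$ of $r$ members of
$J$ with $t_s(x)\ge1$. For $\sigma\in\{-1,1\}^{J'}$ put
$$
\lambda_s^\sigma=\begin{cases}2t_s(x)+\sigma_s,&s\in J',\\
2t_s(x)_+,&s\in J\setminus J',\end{cases}
\qquad\qquad v^\sigma=\theta\sum_{s\in J}\lambda^\sigma_s a_s .
$$
Let $V(x)$ be the set of all $v^\sigma$.

The sequence $J$ is one of the candidates in the maximum defining $\Phi(z)$, and
$t_s(z)-t_s(x)=\ip{a_s}{z-x}$. By Lemma~\ref{lem:square},
$$
\Phi(z)\ge\theta\sum_{s\in J}\big(t_s(z)_+\big)^2
\ge\Phi(x)+\theta\sum_{s\in J}\lambda_s^\sigma\ip{a_s}{z-x}.
$$
This is (a).

We have $0\le\lambda_s^\sigma\le8D+1\le9D$, so $\sum_s\lambda^\sigma_s\le36rD$.
Therefore
$$
\|v^\sigma\|_\infty\le36\,\theta rDw=\tfrac1{20}\sqrt{r/n},\qquad
|\ip{v^\sigma}{x}|\le36\,\theta rD\cdot2w\sqrt{rn}=r/10 .
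$$
This is (b).

Let $\sigma\ne\sigma'$, and let $s$ be the last member of $J$ at which they
differ. Then $v^\sigma-v^{\sigma'}=\pm2\theta(a_s-y)$, where $y$ lies in the span
of the vectors preceding $a_s$ in $J$. By $\eta$-independence, the $\ell_1$-norm
of this difference exceeds $2\theta\eta=2r$. This gives (c), and it shows that
the $2^r$ vectors are distinct.
\end{proof}

\subsection{The regions are disjoint and large}

Let $\mu$ be the uniform probability measure on $[-1,1]^n$. For a balanced
degenerate point $x$ and $v\in V(x)$ put
$$
C(x,v)=\{c\in[-1,1]^n\mid x_j(c_j-v_j)>0\text{ for all }j\},\qquad
C(x)=\bigcup_{v\in V(x)}C(x,v).
$$

\begin{lemma}\label{lem:disjoint}
The sets $C(x)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $c\in C(x,v)$ and let $z\in\cube$ be different from $x$. By
Lemma~\ref{lem:slopes}(a),
$$
\big(\ip cz-\Phi(z)\big)-\big(\ip cx-\Phi(x)\big)\le\ip{c-v}{z-x}
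=-2\sum_{j:\,z_j\ne x_j}x_j(c_j-v_j)<0 .
$$
Thus $x$ is the unique maximizer of $\ip cz-\Phi(z)$ on the cube, and $c$
determines $x$.
\end{proof}

\begin{lemma}\label{lem:large}
For every balanced degenerate point $x$ we have $\mu(C(x))\ge2^{-n-1+r/2}$.
\end{lemma}

\begin{proof}
Let $v\in V(x)$. By Lemma~\ref{lem:slopes}(b), $|v_j|\le1/2$ for all $j$ and
$\|v\|_2^2\le r/400$. Since $\ln(1-y)\ge-y-y^2$ for $|y|\le1/2$,
$$
\mu(C(x,v))=2^{-n}\prod_j(1-x_jv_j)\ge2^{-n}e^{-\ip vx-\|v\|_2^2}
\ge2^{-n}e^{-0.11r}.
$$
Now let $v,v'\in V(x)$ be distinct. We use $1-y\le e^{-y}$ and the identity
$2\max(y,y')=y+y'+|y-y'|$. Together with (b) and (c) they give
\begin{align*}
\mu\big(C(x,v)\cap C(x,v')\big)&=2^{-n}\prod_j\big(1-\max(x_jv_j,x_jv'_j)\big)\\
&\le2^{-n}\exp\Big(-\tfrac12\big(\ip vx+\ip{v'}x+\|v-v'\|_1\big)\Big)
\le2^{-n}e^{-0.9r}.
\end{align*}
By the Bonferroni inequality,
$$
2^n\mu(C(x))\ge2^re^{-0.11r}-\tfrac12\,4^re^{-0.9r}
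=2^re^{-0.11r}\Big(1-\tfrac12\big(2e^{-0.79}\big)^r\Big).
$$
As $2e^{-0.79}<1$ and $2e^{-0.11}>\sqrt2$, the right side is at least
$2^{r/2-1}$.
\end{proof}

By Lemmas~\ref{lem:disjoint} and~\ref{lem:large}, there are at most
$2^{n+1-r/2}$ balanced degenerate points. Adding the unbalanced points, counted
in~\eqref{eq:unbalanced}, we obtain Theorem~\ref{thm:degenerate}.

\subsection{Examples}

Three examples explain the form of Theorems~\ref{thm:switching}
and~\ref{thm:degenerate}. In all of them $n$ is even.

\paragraph{One slice.}
The polytope $\sum_jx_j=0$ has two inequalities and contains a
$\Theta(n^{-1/2})$ fraction of the cube. If it contains $x$, then on $Q(x,I')$
every free variable is sensitive at $x$, so the decision tree depth is $|I'|$.
Hence an exponentially small failure probability is impossible unless linear
forms are queried. Parity is constant on this polytope, so it cannot replace
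inner product in Theorem~\ref{thm:main}(ii).

\paragraph{Nearly parallel inequalities.}
Consider the $n$ inequalities $x_i+\sum_jx_j\le1$. At each point of the slice
above all of them hold, and all are within $2$ of equality. Their normals are
linearly independent. So $\eta$-independence cannot be replaced by linear
independence in Theorem~\ref{thm:degenerate}.

\paragraph{Disjoint inequalities.}
Let $r\ge4$, and split the variables into $4r$ groups of the same even size
$h>\eta$. Require the sum over each group to be at most $0$. The points where all
these sums vanish are degenerate, and their fraction is at least
$(h+1)^{-4r}\ge n^{-4r}$. So the exponent in Theorem~\ref{thm:degenerate} is
optimal up to a factor $O(\log n)$.

\section{Proof of the Switching Lemma}\label{sec:switching}

Let $K$ be a $(2^r,w)$-polytope, and let $x,I,I'$ be as in the definition of a
$(p,q)$-random subcube. Put
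$$
D=2wm,\qquad\eta=720\,r^{3/2}Dw\sqrt n,\qquad Q=Q(x,I).
$$
Condition~\eqref{eq:condition} implies
\begin{equation}\label{eq:params}
p\eta=\frac{120\,r^{3/2}m^2w^2}{\sqrt n}\le\frac1{16},\qquad\qquad
2wm+1\le\sqrt n .
\end{equation}
We exclude four bad events. Outside the first three, $K$ is a narrow CNF on each
of a small number of slices of $Q$. The fourth concerns the choice of $I'$.

\subsection{From a polytope to CNFs}

The first bad event is $|I|>m$. It requires more than $m/2$ blocks to be chosen,
while the expected number is at most $m/12$. By the Chernoff bound its
probability is at most $(e/6)^{m/2}\le2^{-r/2}$. Outside this event,
\begin{equation}\label{eq:variation}
|u_s(z)-u_s(x)|\le D\qquad\text{for all $s$ and all }z\in Q .
\end{equation}

The second bad event is that $x$ is $(4r,D,\eta)$-degenerate. By
Theorem~\ref{thm:degenerate} its probability is at most $4\cdot2^{-r/2}$.

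If $u_s(x)>D$ for some $s$, then~\eqref{eq:variation} shows that $K$ vanishes on
$Q$, and there is nothing to prove. So fix a nondegenerate $x$ with $u_s(x)\le D$
for all $s$, and let
$$
A=\{s\mid u_s(x)\ge-D\}.
$$
Whenever~\eqref{eq:variation} holds, the inequalities outside $A$ are satisfied
on all of $Q$.

Choose a sequence $J$ of members of $A$ whose normals are $\eta$-independent and
which cannot be extended. Since $x$ is not degenerate, $|J|<4r$. By maximality,
for every $s\in A$ we can write
\begin{equation}\label{eq:decomposition}
a_s=y_s+e_s,\qquad y_s\in\operatorname{span}\{a_i\mid i\in J\},\qquad
\|e_s\|_1\le\eta .
\end{equation}
We fix $J$ and the vectors $e_s$ as functions of $x$ alone. In particular, they
are independent of~$I$.

For $s\in A$ and a block $B$ put
$$
\omega_{s,B}=\min\Big(1,\ 8r\sum_{j\in B}|e_{s,j}|\Big),\qquad
W_s=\sum_{B\subseteq I}\omega_{s,B}.
$$
The third bad event is that $W_s\ge4r$ for some $s\in A$. We have
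$\sum_B\omega_{s,B}\le8r\eta$, and $e^\omega\le1+2\omega$ for $\omega\in[0,1]$.
So by~\eqref{eq:params},
$$
\E_I\big[e^{W_s}\big]\le\prod_B(1+2p\,\omega_{s,B})\le e^{16rp\eta}\le e^r .
$$
By Markov's inequality and a union bound over $s$, the third event has
probability at most $2^re^{-3r}\le2^{-r}$.

\begin{claim}\label{cl:cnf}
Suppose that none of the three events occurs. Then the forms $\ip{a_i}{\cdot}$,
$i\in J$, cut $Q$ into at most $n^{2r}$ slices, and on each slice $K$ agrees with
a CNF of width at most $8r$.
\end{claim}

\begin{proof}
Each form takes at most $2wm+1\le\sqrt n$ values on $Q$. This gives the bound on
the number of slices.

Fix a slice and $s\in A$. Let $H_s$ be the union of the blocks $B\subseteq I$
with $\omega_{s,B}=1$. From $W_s<4r$ we get
$$
|H_s|<8r,\qquad\qquad\sum_{j\in I\setminus H_s}|e_{s,j}|<\frac12 .
$$
Let $z,z'$ be points of the slice that agree on $H_s$. Then $\ip{y_s}{z-z'}=0$,
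so by~\eqref{eq:decomposition}
$$
|\ip{a_s}{z-z'}|=|\ip{e_s}{z-z'}|\le2\sum_{j\in I\setminus H_s}|e_{s,j}|<1 .
$$
The left side is an integer, hence zero. Thus on the slice the value of $u_s$
depends only on the variables in $H_s$.

For each $s\in A$, take every assignment to $H_s$ that occurs at a point of the
slice violating inequality $s$, and write the clause forbidding this assignment.
The conjunction of all these clauses agrees with $K$ on the slice.
\end{proof}

\subsection{From CNFs to decision trees}

The set $J$ and the CNFs were constructed from the whole point $x$. To apply
Fact~\ref{fact:hastad} we need them to be independent of the values of $x$ on
$I$, so we now choose them again.

Call a subcube $Q$ \emph{good} if there are at most $4r$ inequalities of $K$
whose forms cut $Q$ into at most $n^{2r}$ slices, on each of which $K$ agrees
with a CNF of width at most $8r$. This property depends only on $Q$, and it
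holds in particular if $K$ vanishes on $Q$. By the previous subsection, $Q(x,I)$
is good with probability at least $1-5\cdot2^{-r/2}-2^{-r}$. For each good
subcube we fix one suitable set of inequalities and one CNF for each slice.

Condition on $Q(x,I)$ being a given good subcube $Q$. Then $x$ is uniform in $Q$,
so $Q(x,I')$ is a $q$-random restriction of $Q$. The fourth bad event is that one
of the fixed CNFs has decision tree depth at least $d=\lceil3r\log n\rceil$ after
this restriction. Since $5q\cdot8r=1/2$, Fact~\ref{fact:hastad} bounds its
probability by
$$
n^{2r}\,2^{-d}\le n^{-r}\le2^{-r}.
$$
Outside this event, $K$ is $(4r,3r\log n)$-simple on $Q(x,I')$. The total failure
probability is at most $5\cdot2^{-r/2}+2\cdot2^{-r}\le7\cdot2^{-r/2}$.
Theorem~\ref{thm:switching} is proved.

\section{Lower Bounds for Inner Product}\label{sec:lower}

We now deduce Theorem~\ref{thm:main}. The blocks are the pairs $\{2i-1,2i\}$. Put
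$$
r=\lfloor c_0\kappa\rfloor,\qquad m=\lceil5\cdot10^6\,r^3\log n\rceil ,
$$
where $c_0>0$ is a small absolute constant. We have
$$
r^{3/2}m^2w^2=O\big(r^{15/2}(w\log n)^2\big)=O\big(c_0^{15/2}\sqrt n\big),
$$
so~\eqref{eq:condition} holds if $c_0$ is small enough. We take $\kappa_0$ so
large that $r\ge16$. Then $r/4\ge c\kappa$ with $c=c_0/8$.

Consider a $(p,q)$-random subcube $Q(x,I')$ with $p,q$ as in
Theorem~\ref{thm:switching}. Let $T$ be the union of the blocks contained in
$I'$, and write $|T|=2t$. The number $t$ is binomial with mean
$$
\frac n2\,pq^2=\frac m{153600\,r^2}\ge32\,r\log n .
$$
By the Chernoff bound, $t<16r\log n$ with probability at most
$e^{-4r\log n}\le2^{-r}$. As in Section~\ref{sec:switching}, $|I|>m$ with
probability at most $2^{-r/2}$. So with probability at least $1-2\cdot2^{-r/2}$,
\begin{equation}\label{eq:t}
2^{t/2}\ge n^{8r}\qquad\text{and}\qquad|T|\le m .
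\end{equation}
Let $Q'=Q(x,T)\subseteq Q(x,I')$. Every pair outside $T$ is fixed on $Q'$, so
$\IP_n$ restricts to $\pm\IP_{2t}$ there.

\begin{lemma}\label{lem:rectangles}
Suppose $|T|\le m$ and a polytope $K$ of weight $w$ is $(4r,3r\log n)$-simple on
$Q(x,I')$. Then $Q'$ can be partitioned into at most $n^{7r}$ rectangles on each
of which $K$ is constant.
\end{lemma}

\begin{proof}
On $Q'$, each of the at most $4r$ forms is a constant plus a sum over the row
variables plus a sum over the column variables. Each of these sums takes at most
$2wm+1\le\sqrt n$ values. Fixing all of them partitions $Q'$ into at most
$n^{4r}$ rectangles, each contained in one slice. The leaves of the decision tree
for that slice are subcubes, hence rectangles. They split each part into at most
$n^{3r}$ rectangles on which $K$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Suppose a circuit of size $S\le2^{r/4}$ computes $\IP_n$. Let
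$g_1,\ldots,g_k\colon\cube\to\{0,1\}$ be its middle gates, so $k\le S$. After a
small change of the output threshold we have
$$
\IP_n=\operatorname{sign}F,\qquad F=\gamma_0+\sum_{i=1}^k\gamma_ig_i ,
$$
where the $\gamma_i$ are real and $F$ has no zeros on the cube.

Each $g_i$ is a $(2^r,w)$-polytope or its complement. By
Theorem~\ref{thm:switching}, the probability that one of these polytopes is not
simple on $Q(x,I')$, or that~\eqref{eq:t} fails, is at most
$$
(7S+2)\,2^{-r/2}\le9\cdot2^{-r/4}<1 .
$$
Fix an outcome for which neither happens. By Lemma~\ref{lem:rectangles}, the
matrix of each $g_i$ on $Q'$ has rank at most $n^{7r}$. So the matrix of $F$ on
$Q'$ has rank at most
$$
1+2^{r/4}n^{7r}<n^{8r}\le2^{t/2}.
$$
Its sign pattern is $\pm\IP_{2t}$, which contradicts Fact~\ref{fact:forster}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Given $Q'$, the point $x$ is uniform in $Q'$. So $\E[K\cdot\IP_n]$ is the
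expectation, over the choice of $Q'$, of the average of $K\cdot\IP_n$ on $Q'$.
With probability at least $1-9\cdot2^{-r/2}$, the polytope $K$ is simple on
$Q(x,I')$ and~\eqref{eq:t} holds. In that case Lemma~\ref{lem:rectangles} and
Fact~\ref{fact:lindsey} bound the absolute value of the average by
$n^{7r}2^{-t/2}\le2^{-r}$. Otherwise it is at most~$1$. Hence, using $r\ge16$,
\[
|\E[K\cdot\IP_n]|\le10\cdot2^{-r/2}\le2^{-r/4}\le2^{-c\kappa}. \qedhere
\]
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{CM} A.~Chattopadhyay and N.~S. Mande. A short list of equalities induces
large sign rank. In \emph{FOCS}, 2018.

\bibitem{CR} L.~Chen and H.~Ren. Strong average-case lower bounds from
non-trivial derandomization. In \emph{STOC}, 2020.

\bibitem{CSS} R.~Chen, R.~Santhanam, and S.~Srinivasan. Average-case lower bounds
and satisfiability algorithms for small threshold circuits. \emph{Theory of
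Computing}, 14, 2018.

\bibitem{DPR} M.~DiCicco, V.~Podolskii, and D.~Reichman. Nearest neighbor
complexity and Boolean circuits. In \emph{ITCS}, 2025.

\bibitem{Forster} J.~Forster. A linear lower bound on the unbounded error
probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 65, 2002.

\bibitem{FKLMSS} J.~Forster, M.~Krause, S.~V. Lokam, R.~Mubarakzjanov,
N.~Schmitt, and H.~U. Simon. Relations between communication complexity, linear
arrangements, and computational complexity. In \emph{FSTTCS}, 2001.

\bibitem{HMPST} A.~Hajnal, W.~Maass, P.~Pudl\'ak, M.~Szegedy, and G.~Tur\'an.
Threshold circuits of bounded depth. \emph{J. Comput. Syst. Sci.}, 46, 1993.

\bibitem{HP} K.~A. Hansen and V.~V. Podolskii. Polynomial threshold functions and
Boolean threshold circuits. \emph{Inf. Comput.}, 240, 2015.

\bibitem{HKM} P.~Harsha, A.~Klivans, and R.~Meka. An invariance principle for
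polytopes. \emph{J. ACM}, 59, 2012.

\bibitem{Hastad} J.~H\aa stad. Almost optimal lower bounds for small depth
circuits. In \emph{STOC}, 1986.

\bibitem{HG} J.~H\aa stad and M.~Goldmann. On the power of small-depth threshold
circuits. \emph{Comput. Complexity}, 1, 1991.

\bibitem{Kane} D.~M. Kane. The average sensitivity of an intersection of half
spaces. In \emph{STOC}, 2014.

\bibitem{KW} D.~M. Kane and R.~Williams. Super-linear gate and super-quadratic
wire lower bounds for depth-two and depth-three threshold circuits. In
\emph{STOC}, 2016.

\bibitem{KOS} A.~Klivans, R.~O'Donnell, and R.~A. Servedio. Learning geometric
concepts via Gaussian surface area. In \emph{FOCS}, 2008.

\bibitem{ODonnell} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge
University Press, 2014.

\bibitem{OST} R.~O'Donnell, R.~A. Servedio, and L.-Y. Tan. Fooling polytopes.
\emph{J. ACM}, 69, 2022.

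\bibitem{PPZ} R.~Paturi, P.~Pudl\'ak, and F.~Zane. Satisfiability coding lemma.
In \emph{FOCS}, 1997.

\bibitem{RS} A.~A. Razborov and A.~A. Sherstov. The sign-rank of $\mathsf{AC}^0$.
\emph{SIAM J. Comput.}, 39, 2010.

\bibitem{RW} A.~A. Razborov and A.~Wigderson. $n^{\Omega(\log n)}$ lower bounds
on the size of depth-3 threshold circuits with AND gates at the bottom.
\emph{Inf. Process. Lett.}, 45, 1993.

\bibitem{ST} R.~A. Servedio and L.-Y. Tan. Fooling intersections of low-weight
halfspaces. In \emph{FOCS}, 2017.

\bibitem{Tomar} T.~S. Tomar. Lower bounds for inner product and Kronecker powers:
composite moduli, threshold gates, and linear circuits of every depth.
arXiv:2612.00720, 2026.

\bibitem{Williams} R.~Williams. New algorithms and lower bounds for circuits with
linear threshold gates. In \emph{STOC}, 2014.

\end{thebibliography}
}

\end{document}
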